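\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,mathtools,amssymb,enumitem}
\usepackage[UKenglish]{babel}

\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathop{{}\mathbb{E}}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\per}{per}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A counting blow-up lemma for sparse hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that counts of small subgraphs, rooted at single vertices, determine the number of copies of every spanning bounded-degree hypergraph in a sparse host, up to a factor $(1\pm\eps)^n$. We deduce a local-to-global principle for labelling hypergraphs so that all edge sums are prime. In particular, Filz's prime circle conjecture holds for all large $n$.
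\end{abstract}
\maketitle

\section{Introduction}

The regularity method gives two kinds of information about a random-like structure. A \emph{counting lemma} says how many copies of a small graph it contains. The \emph{blow-up lemma} of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} says that it contains a copy of every spanning graph of bounded degree. Allen, Davies and Skokan~\cite{ADS} developed a vertex-by-vertex embedding method for sparse hypergraphs, and named a blow-up lemma in that setting as its intended destination. Their results count homomorphisms, and their sample application embeds hypergraphs on $\eps p^\Delta n$ vertices into a host with $n$ vertices and density $p$.

In this paper we prove a theorem which is at once a counting lemma and a blow-up lemma. Here is its simplest case. Suppose that an $n$-vertex $k$-uniform hypergraph has density $p\ge n^{-\eta}$, and that every small hypergraph appears at every vertex as often as it would in a random hypergraph, up to a factor $1\pm\eta$. Then each $n$-vertex $k$-uniform hypergraph $H$ of bounded degree has
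\[
(1\pm\eps)^n p^{e(H)}n!
\]
labelled copies in it. The full statement, Theorem~\ref{thm:main}, allows edges of all sizes, weights, image restrictions, any number of parts up to $\sqrt n$, and a different host for each edge of $H$.

\subsection{Linear forms conditions and the primes}

Hypotheses on small subgraph counts are known as \emph{linear forms conditions}. Their error $\eta$ is a constant and may be far larger than the density, so a small set of exceptional tuples can contain the whole neighbourhood of a vertex. This makes spanning problems delicate. On the other hand, such conditions are exactly what sparse counting lemmas deliver~\cite{CFZ,ADS}, and they are known unconditionally for the primes~\cite{GT,GT2,GTZ}.

We exploit this to prove a spanning result about primes. The vertices of a large bounded-degree uniform hypergraph can be labelled $1,\dots,n$ with every edge summing to a prime, provided the corresponding congruence problem for one fixed modulus has a solution (Theorem~\ref{thm:primes}). For planar graphs the only obstruction is parity (Corollary~\ref{cor:planar}). The case of an even cycle is the \emph{prime circle problem} of Filz~\cite{Filz}. Chen, Fu and Guo~\cite{CFG} solved it for infinitely many $n$, and we know of no earlier solution for all large even $n$.

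\subsection{Related work}

Keevash~\cite{Keevash} proved a blow-up lemma for dense hypergraphs. Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} proved blow-up lemmas for subgraphs of random and jumbled graphs. Ehard and Joos~\cite{EJ} pack spanning hypergraphs into sparse hosts in which \emph{every} bounded family of $(k-1)$-sets has the expected joint neighbourhood; for the primes, this hypothesis would amount to cases of the Hardy--Littlewood conjecture. For random hosts, the recent method of Campos and Cheng~\cite{CC} reaches much lower densities than we do.

The closest work is a sparse hypergraph blow-up lemma of Allen, B\"ottcher, Davies, Hng and Skokan, which appears in Hng's thesis~\cite{Hng}. It also works from small and rooted subgraph counts, and the existence of one spanning copy under hypotheses of this kind should be credited to it. We have not compared the two sets of hypotheses in detail, and do not claim that ours contain theirs. To our knowledge, the following are new: the two-sided count of spanning copies, the independence of the constants from the number of parts and the degree of the reduced hypergraph, and the results on primes, which need this independence.

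Our proof borrows several ideas. Embedding by a sequence of perfect matchings goes back to R\"odl and Ruci\'nski~\cite{RR}. Using second moments to keep counts correct during an embedding comes from~\cite{ADS}. Cutting a matching problem into random pieces to gain concentration follows Ehard, Glock and Joos~\cite{EGJ}. Lemma~\ref{lem:round} is a known consequence of the van der Waerden inequality; compare~\cite{CK,AO}.

\subsection{Organisation}

Section~\ref{sec:main} states our results, and Section~\ref{sec:sketch} sketches the proof. Section~\ref{sec:tools} contains three auxiliary lemmas. In Section~\ref{sec:ideal} we construct a random homomorphism, which in Section~\ref{sec:lower} we turn into a random bijection to prove the lower bound. The upper bound is proved in Section~\ref{sec:upper}, and the results on primes in Section~\ref{sec:primes}.

\section{Main concepts and results}\label{sec:main}

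\subsection{Hosts and patterns}

A \emph{hypergraph} $H$ on $X$ is a family of non-empty subsets of $X$; it need not be uniform or down-closed. Two vertices are \emph{neighbours} if some edge contains both. Distances refer to this relation, and $\Delta(H)$ is the largest number of neighbours of a vertex. Throughout, $n=|X|$.

A \emph{host} $\cG$ for $H$ consists of partitions $X=\bigcup_{j\in J}X_j$ and $V=\bigcup_{j\in J}V_j$ with $|X_j|=|V_j|$, together with a weight function
\[
g_e\colon\prod_{x\in e}V_x\to[0,\infty)\qquad\text{for each }e\in H,
\]
where $V_x=V_j$ for $x\in X_j$. The main example is the indicator function of a hypergraph divided by its density. All maps $\phi\colon X\to V$ are required to satisfy $\phi(x)\in V_x$. The \emph{weight} of $\phi$ is $\cG(\phi)=\prod_{e\in H}g_e(\phi|_e)$, and $\cG^*(H)$ denotes the average weight of a \emph{bijective} $\phi$.

A \emph{pattern} is a hypergraph $F$ with a map $\pi\colon V(F)\to X$ that sends each edge of $F$ bijectively onto an edge of $H$. Its \emph{count} is
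\[
\cG(F)=\E\prod_{f\in F}g_{\pi(f)}\big((y_u)_{u\in f}\big),
\]
where the $y_u\in V_{\pi(u)}$ are independent and uniform. The \emph{rooted count} $\cG(F;u\to v)$ is the same expectation with $y_u=v$ held fixed.

\subsection{Typicality}

Given $L$, for $x\in X$ and $v\in V_x$ let $\err(x,v)$ be the maximum of $|\cG(F;u\to v)-1|$ over all patterns $F$ with at most $L$ vertices and all $u$ with $\pi(u)=x$.

\begin{definition}
The host $\cG$ is \emph{$(\eta,L)$-typical} if the following hold.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Every pattern $F$ with at most $L$ vertices has $\cG(F)=1\pm\eta$.
\item\label{T2} For all $j\in J$ and $v\in V_j$ we have $\sum_{x\in X_j}\err(x,v)\le\eta|X_j|$.
\item\label{T3} All weights are at most $n^\eta$, and for each $j\in J$ at most $\eta|X_j|$ vertices $x\in X_j$ have $\{x\}\in H$.
\end{enumerate}
\end{definition}

Condition~\ref{T1} is the conclusion of a counting lemma. Condition~\ref{T2} plays the role of super-regularity, and something like it is needed because~\ref{T1} does not exclude isolated vertices. Edges of size one encode image restrictions.

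\subsection{Counting and embedding results}

We write $(1\pm\eps)^n$ for a quantity between $(1-\eps)^n$ and $(1+\eps)^n$.

\begin{theorem}[Counting blow-up lemma]\label{thm:main}
For all $\Delta\ge1$ and $0<\eps<1$ there exist $L$, $n_0$ and $\eta>0$ such that the following holds. Let $H$ be a hypergraph on $n\ge n_0$ vertices with $\Delta(H)\le\Delta$, and let $\cG$ be an $(\eta,L)$-typical host for $H$ whose parts have size at least $\sqrt n$. Then
\[
\cG^*(H)=(1\pm\eps)^n .
\]
In particular, some bijection has positive weight.
\end{theorem}

The case described in the introduction follows by taking one part and letting each $g_e$ be $1/p$ times the indicator function of the host.

\subsection{Labellings with prime sums}

A \emph{labelling} of $H$ is a bijection $X\to\{1,\dots,n\}$, and an \emph{edge sum} is the sum of the labels on an edge. Let $P_q(H)$ be the number of labellings in which every edge sum is a prime greater than $q$. Let $N_q(H)$ be the number in which no edge sum has a prime factor at most $q$. Put $\alpha_q=\prod_{p\le q}\frac p{p-1}$, the product being over primes.

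\begin{theorem}\label{thm:primes}
For all $k\ge2$, $\Delta\ge1$ and $0<\eps<1$, and every sufficiently large $q$, there exists $n_0$ such that each $k$-uniform hypergraph $H$ on $n\ge n_0$ vertices with $\Delta(H)\le\Delta$ satisfies
\[
P_q(H)=(1\pm\eps)^n\Big(\frac{\alpha_q}{\log n}\Big)^{e(H)}N_q(H).
\]
In particular, $P_q(H)>0$ if and only if $N_q(H)>0$.
\end{theorem}

\begin{corollary}\label{cor:planar}
For each $\Delta$ there exists $n_0$ such that the following holds. A planar graph with $n\ge n_0$ vertices and maximum degree at most $\Delta$ has a labelling in which all edge sums are prime if and only if it has a proper $2$-colouring with classes of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$.
\end{corollary}

This covers all large even cycles, paths and rectangular grids.

\section{A sketch of the proof}\label{sec:sketch}

We first ignore injectivity. Colour $H$ with boundedly many \emph{levels}, and embed it level by level, choosing each image in proportion to the weight of the edges it completes. The total weight available to a vertex $z$ is then determined by a bounded set of ancestors, and by~\ref{T1} it has small variance. We forbid any choice which greatly increases the conditional second moment of its deviation from $1$. This gives an \emph{ideal process} which never gets stuck. By~\ref{T2}, the forbidden choices remain rare even after conditioning on a given host vertex being used.

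We then cut $X$ and $V$ into random blocks of size about $n^{1/8}$. In each block the transition probabilities of the ideal process form a matrix which is entrywise close to a doubly stochastic one. We round this matrix to a random perfect matching with nearly the ideal marginals. No block has much influence on any other, so the statistics needed later are concentrated. Choosing each matching with maximum entropy gives the lower bound.

The upper bound is separate. It follows from Br\'egman's inequality, once a moment estimate has disposed of the bijections which give too many vertices too much available weight.

\section{Colourings and matchings}\label{sec:tools}

We use the inequalities of Hoeffding (also for sampling without replacement), Azuma and McDiarmid in their standard forms.

\begin{lemma}\label{lem:colour}
Let $P$ be a graph on $n$ vertices with maximum degree at most $D$, where $n$ is large in terms of $D$. Suppose that its vertices are partitioned into cells of size at least $n^{1/3}$. Then $P$ has a proper colouring with $2D+2$ colours in which each colour occupies at least a $1/(8D+8)$ fraction of each cell.
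\end{lemma}

\begin{proof}
Colour uniformly at random, and uncolour each vertex which has a neighbour of the same colour. A vertex retains a given colour with probability at least $1/(4D+4)$. The number of vertices of a cell $Y$ which do so depends on at most $(D+1)|Y|$ choices, each changing it by at most $D+1$. By McDiarmid's inequality and a union bound, some outcome has all the required fractions. Complete it greedily.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $0<\gamma\le1/10$, and let $M$ be a non-negative $b\times b$ matrix with row sums $1$ such that
\begin{equation}\label{eq:mix}
\sum_{v'}\big|(M^{\mathsf T}M)(v,v')-1/b\big|\le\gamma\qquad\text{for every column }v.
\end{equation}
Then there is a doubly stochastic matrix $M'$ with $M'(x,v)=(1\pm4\gamma)M(x,v)$ for all $x,v$.
\end{lemma}

\begin{proof}
The column sums of $M$ are $c(v)=\sum_{v'}(M^{\mathsf T}M)(v,v')=1\pm\gamma$. The matrix $\Lambda=\operatorname{diag}(c)-M^{\mathsf T}M$ is symmetric and annihilates constant vectors, so it preserves the space of vectors with sum zero. For $f$ in this space, \eqref{eq:mix} gives $\|\Lambda f-f\|_\infty\le2\gamma\|f\|_\infty$. Since $1-c$ has sum zero, $\Lambda f=1-c$ therefore has a solution with $\|f\|_\infty\le\gamma/(1-2\gamma)\le2\gamma$. Set
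\[
M'(x,v)=M(x,v)\big(1+f(v)-(Mf)(x)\big).
\]
The row sums of $M'$ are $1$, and its column sums are $c+\Lambda f=1$.
\end{proof}

We need two classical facts. A doubly stochastic $b\times b$ matrix has permanent at least $b!/b^b$~\cite{Ego,Fal}. A non-negative matrix with the same support as a doubly stochastic matrix can be made doubly stochastic by positive scalings of its rows and columns~\cite{SK}.

\begin{lemma}\label{lem:round}
For each doubly stochastic $b\times b$ matrix $M$ there is a distribution $P$ on permutations $\tau$ under which $\tau(x)=v$ has probability $M(x,v)$, and for which
\[
D(P):=\E_{\tau\sim P}\log\frac{P(\tau)}{\prod_xM(x,\tau(x))}\le\log\frac{b^b}{b!}.
\]
\end{lemma}

\begin{proof}
Let $P$ range over distributions on the permutations supported by $M$, and write $M_P$ for its matrix of marginals. The function $D$ is convex and continuous, so the minimax theorem gives
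\[
\min_{P:M_P=M}D(P)=\sup_Y\min_P\big(D(P)+\langle Y,M-M_P\rangle\big)=\sup_Y\big(\langle Y,M\rangle-\log\per N\big),
\]
where $Y$ ranges over real matrices and $N(x,v)=M(x,v)e^{Y(x,v)}$. Write $N(x,v)=\alpha_xN'(x,v)\beta_v$ with $N'$ doubly stochastic. Summing over the support of $M$, we have
\[
\sum_x\log\alpha_x+\sum_v\log\beta_v=\sum M\log\frac N{N'}=\langle Y,M\rangle+\sum M\log\frac M{N'}\ge\langle Y,M\rangle,
\]
because relative entropy is non-negative in each row. Hence $\log\per N\ge\langle Y,M\rangle+\log(b!/b^b)$.
\end{proof}

\section{The ideal process}\label{sec:ideal}

Until the end of Section~\ref{sec:upper} we work in the setting of Theorem~\ref{thm:main}. Implied constants depend only on $\Delta$. We choose $L$ large and $\delta$ small in terms of $\Delta$ and $\eps$, then $\eta$ small, and finally $n$ large. An expectation over a vertex or a coordinate $\phi(y)$ is uniform, on $V_y$ unless another set is indicated.

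\subsection{Levels, rounds and classes}

We apply Lemma~\ref{lem:colour} three times.
\begin{enumerate}[label=(\roman*)]
\item Apply it to the neighbour relation, with cells $X_j$. Call the colours \emph{levels}, and number them $1,\dots,\ell$, where $\ell=2\Delta+2$.
\item Apply it to the relation of being at distance at most $2\ell$, with the cells split by level. Call the pairs (level, new colour) \emph{rounds}, and number them $1,\dots,R$ lexicographically. Write $\rho(x)$ for the round of $x$.
\item Apply it to the relation of being at distance at most $4\ell R$, with the cells split by round. The cells split by this last colouring are the \emph{classes}.
\end{enumerate}
Thus $R=O(1)$. Each class lies in one round and one part $X_j$, and has size at least $c|X_j|$ for some $c=c(\Delta)>0$.

Let $H_x$ be the set of edges whose vertex of highest level is $x$, and put
\[
w_x=\prod_{e\in H_x}g_e(\phi|_e),\qquad r_x=\E_{\phi(x)}w_x .
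\]
Then $\cG(\phi)=\prod_xw_x$ and $w_x\le n^{O(\eta)}$. Besides $\phi(x)$, these functions depend only on the images of the neighbours of $x$ of lower level. We write $w_x(v)$ for $w_x$ with $\phi(x)=v$, and similarly for other functions indexed by $x$.

Let $A(z)$ be the set of vertices other than $z$ that can be reached from $z$ along a path of decreasing levels. Any two vertices of $A(z)\cup\{z\}$ are within distance $2\ell$, so lie in different rounds.

Call a set \emph{closed} if, together with any $x$, it contains every $y$ with $\rho(y)<\rho(x)$ within distance $2\ell$ of $x$. Let $S(x)$ be the smallest closed set containing $x$, with $x$ removed. This set is closed, has size $O(1)$, and lies in rounds before $\rho(x)$. The vertices of $S(x)\cup\{x\}$ are within distance $2\ell R$ of $x$, so lie in different classes.

\subsection{Safe choices}

For $z\in X$ and $0\le t\le R$ define
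\[
\Phi_z^t=\E\Big[(r_z-1)^2\prod_{y\in A(z),\,\rho(y)>t}w_y\Big],
\]
where the expectation is over the coordinates in $A(z)$ of round greater than $t$. This is a function of the coordinates in $A(z)$ of round at most $t$. If $x\in A(z)$ has round $t$, then
\begin{equation}\label{eq:mart}
\Phi_z^{t-1}=\E_{\phi(x)}\big[w_x\Phi_z^t\big],
\end{equation}
and if there is no such $x$ then $\Phi_z^{t-1}=\Phi_z^t$.

Put $\theta_t=\delta^{R+2-t}$. Expanding the square shows that $\Phi_z^0=\cG(F_2)-2\cG(F_1)+\cG(F_0)$, where $F_i$ consists of $A(z)$ and $i$ copies of $z$. Hence $\Phi_z^0\le4\eta\le\theta_0$ by~\ref{T1}.

We say that $x$ is \emph{safe} for $\phi$ if $\Phi_z^{\rho(x)}\le\theta_{\rho(x)}$ for each of the $O(1)$ vertices $z$ with $x\in A(z)$. Let $\sigma_x$ be the indicator of this event, and let $s_x=\E_{\phi(x)}[w_x\sigma_x]$.

\begin{lemma}\label{lem:safe}
There is $C_0=O(1)$ such that $|s_x-1|\le C_0\delta$ whenever all vertices of $S(x)$ are safe.
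\end{lemma}

\begin{proof}
Let $t=\rho(x)$, and suppose that $z=x$ or $x\in A(z)$. Then $\Phi_z^{t-1}$ equals either $\Phi_z^0$ or $\Phi_z^{\rho(y)}$, where $y$ is the last vertex of $A(z)$ before round $t$. Such a $y$ lies in $S(x)$ and so is safe. In both cases $\Phi_z^{t-1}\le\theta_{t-1}$.

Taking $z=x$ gives $(r_x-1)^2\le\delta^2$. For each other $z$, Markov's inequality and~\eqref{eq:mart} show that the choices of $\phi(x)$ with $\Phi_z^t>\theta_t$ contribute at most $\theta_{t-1}/\theta_t=\delta$ to $r_x$.
\end{proof}

Define $K_x=w_x\sigma_x/s_x$ if $|s_x-1|\le C_0\delta$, and $K_x=1$ otherwise. Then $K_x$ depends only on the coordinates in $S(x)\cup\{x\}$, and we always have $\E_{\phi(x)}K_x=1$ and $K_x\le n^{O(\eta)}$. The ideal process chooses the images round by round, with densities $K_x$. For each closed set $S$ we have
\begin{equation}\label{eq:density}
\prod_{y\in S}K_y=(1\pm O(\delta))^{|S|}\prod_{y\in S}w_y\sigma_y .
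\end{equation}
Indeed, if all vertices of $S$ are safe this follows from Lemma~\ref{lem:safe}. Otherwise the same lemma gives $K_y=0$ for an earliest unsafe $y$, and both sides vanish.

\subsection{The process seen from a host vertex}

For $v,v'\in V_x$ let
\[
C_x(v,v')=\E\Big[K_x(v)K_x(v')\prod_{y\in S(x)}K_y\Big],\qquad\kappa(x,v)=\E_{v'}|C_x(v,v')-1|,
\]
where the first expectation is over the coordinates in $S(x)$.

\begin{lemma}\label{lem:kappa}
For each class $Y\subseteq X_j$ and each $v\in V_j$ we have $\E_{x\in Y}\kappa(x,v)=O(\delta)$.
\end{lemma}

\begin{proof}
Fix $x\in Y$, and put $\beta=\err(x,v)$. Let
\[
\Omega=w_x(v)w_x(v')\prod_{y\in S(x)}w_y,\qquad C^\circ(v,v')=\E\Omega .
\]
Then $\E_{v'}C^\circ$ is the count, rooted at $v$, of a pattern consisting of $S(x)$ and two copies of $x$. So $\E_{v'}C^\circ=1\pm\beta$.

As in~\eqref{eq:density}, the integrand of $C_x$ equals $(1\pm O(\delta))\Omega$ if $S(x)$ and both copies of $x$ are safe, and equals zero otherwise. The indicator that one of these vertices $y$ is unsafe is at most $\theta_0^{-1}\sum_{z:y\in A(z)}\Phi_z^{\rho(y)}$.

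Each $\Phi_z^{\rho(y)}$ here depends only on coordinates in $S(x)\cup\{x\}$, by closedness. Enlarge the above pattern by new copies of the vertices of $A(z)$ after round $\rho(y)$, and by $i$ new copies of $z$, each new vertex $u$ bringing copies of the edges in $H_u$. Every added edge contains a new vertex, so no edge is repeated. If $N_i=1\pm\beta$ is the resulting count rooted at $v$, then
\[
\E_{v'}\E\big[\Omega\,\Phi_z^{\rho(y)}\big]=N_2-2N_1+N_0\le4\beta .
\]
It follows that
\begin{equation}\label{eq:compare}
\E_{v'}|C_x-C^\circ|=O(\delta)(1+\beta)+O(\beta/\theta_0).
\end{equation}

If $\{x\}\notin H$, then $\E_{v'}(C^\circ)^2$ is also a rooted count, with two copies of $S(x)$ and two copies of $x$. Hence $\E_{v'}|C^\circ-1|\le\sqrt{3\beta}$. If $\{x\}\in H$, we use $\E_{v'}|C^\circ-1|\le2+\beta$ instead. By~\ref{T2} the average of $\beta$ over $x\in Y$ is at most $\eta/c$, and by~\ref{T3} at most an $\eta/c$ fraction of $Y$ has $\{x\}\in H$. Averaging these bounds and~\eqref{eq:compare} proves the lemma, as $\eta$ is small in terms of $\delta$.
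\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Blocks}

Split each class, independently and uniformly at random, into \emph{blocks} of prescribed sizes between $n^{1/8}$ and $3n^{1/8}$. With probability $1-o(1)$ the following hold.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} For any blocks $B,B'$, at most $9$ vertices $x\in B$ have $S(x)\cap B'\ne\emptyset$.
\item\label{B2} For each block $B\subseteq X_j$ and each $v\in V_j$ we have $\E_{x\in B}\kappa(x,v)=O(\delta)$.
\end{enumerate}
For~\ref{B1}, there are no such $x$ if the two blocks lie in one class. Otherwise fix $B'$. Then $O(n^{1/8})$ vertices $x$ have $S(x)\cap B'\neq\emptyset$, and $B$ is a random subset of a class of size at least $c\sqrt n$. So $B$ contains ten of them with probability $O(n^{-10/4})$, and there are at most $n^2$ pairs of blocks. Property~\ref{B2} follows from Lemma~\ref{lem:kappa} and Hoeffding's inequality, since $\kappa\le n^{O(\eta)}$.

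Fix such blocks, list them as $B_1,\dots,B_m$ in order of round, and put $b_i=|B_i|$. Note that each $S(x)$ meets each block at most once. For $x\in B_h$, $v,v'\in V_x$ and $0\le i<h$, define
\[
\psi_x^i=\psi^i_{x,v,v'}=\E\Big[K_x(v)K_x(v')\prod_{y\in S(x)\setminus(B_1\cup\dots\cup B_i)}K_y\Big],
\]
where the expectation is over the coordinates indexing the product. Thus $\psi_x^0=C_x(v,v')$ and $\psi_x^{h-1}=K_x(v)K_x(v')$. Moreover,
\begin{equation}\label{eq:psi}
\psi_x^{i-1}=\E_{\phi(y)}\big[K_y\psi_x^i\big]\quad\text{if }S(x)\cap B_i=\{y\},
\end{equation}
and $\psi_x^{i-1}=\psi_x^i$ if $S(x)\cap B_i=\emptyset$.

Next partition each $V_j$ uniformly at random into sets $U_i$ of size $b_i$, one for each block $B_i\subseteq X_j$. Consider the following functions on $V_j$:
\begin{enumerate}[label=(\alph*)]
\item $K_y$, as a function of $\phi(y)$, with all other coordinates fixed;
\item $K_y\psi^i_{x,v,v'}$ as in~\eqref{eq:psi}, again as a function of $\phi(y)$ alone;
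\item $|C_x(v,v')-1|$, as a function of $v'$.
\end{enumerate}
Call the partition \emph{representative} if, for all $j$, the average of each such function over each $U_i\subseteq V_j$ is within $n^{-1/20}$ of its average over $V_j$. There are $n^{O(1)}$ functions, since each is specified by boundedly many vertices and indices, and all are bounded by $n^{O(\eta)}$. By Hoeffding's inequality, the partition is representative with probability $1-o(1)$. We fix a representative partition.

\subsection{The matching process}

Let $\gamma_t=C_1^t\delta$, where $C_1$ is a large constant depending on $\Delta$. The implied constants in this subsection do not depend on $C_1$, and we take $\delta$ small enough that $\gamma_R<1/100$.

We embed $B_1,B_2,\dots$ in turn. At step $i$, with $B_i$ in round $t$, form the matrix
\begin{equation}\label{eq:M}
M_i(x,v)=\frac{K_x(v)}{\sum_{u\in U_i}K_x(u)}=(1+o(1))\frac{K_x(v)}{b_i},\qquad x\in B_i,\ v\in U_i,
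\end{equation}
where the estimate holds by (a). If $M_i$ violates~\eqref{eq:mix} with $\gamma=\gamma_t$, the process \emph{fails} and stops. Otherwise let $M_i'$ be given by Lemma~\ref{lem:scale}, and choose the bijection $B_i\to U_i$ from the distribution $P_i$ which Lemma~\ref{lem:round} provides for $M_i'$.

\begin{lemma}\label{lem:success}
The process fails with probability $o(1)$.
\end{lemma}

\begin{proof}
Fix a block $B=B_h$ in round $t$, and $v,v'\in U_h$. Put $\lambda=1+5\gamma_{t-1}$. At any step $i$ carried out in a round before $t$, the ratio of $M_i'(y,u)$ to $K_y(u)/b_i$ lies in $[\lambda^{-1},\lambda]$ whenever $K_y(u)>0$. So if $x\in B$ and $S(x)$ meets $B_i$, then (b) and~\eqref{eq:psi} give
\begin{equation}\label{eq:drift}
\lambda^{-1}\big(\psi_x^{i-1}-n^{-1/20}\big)\le\E\big[\psi_x^i\mid\text{steps before }i\big]\le\lambda\big(\psi_x^{i-1}+n^{-1/20}\big).
\end{equation}

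Let $d_x(i)=|S(x)\setminus(B_1\cup\dots\cup B_i)|$, and consider the two sequences
\[
Y_i^\pm=\sum_{x\in B}\lambda^{\pm d_x(i)}\psi_x^i\qquad(0\le i<h),
\]
frozen if the process fails. By~\eqref{eq:drift}, $Y^+$ is a supermartingale and $Y^-$ is a submartingale, apart from drifts which total $O(|B|n^{-1/20})$. They can change only at $O(|B|)$ predetermined steps, and by~\ref{B1} each change is at most $n^{O(\eta)}$. Since $|B|\ge n^{1/8}$, Azuma's inequality shows that with probability at least $1-\exp(-n^{1/50})$ we have
\[
Y^+_{h-1}\le Y_0^++O(|B|n^{-1/20}),\qquad Y^-_{h-1}\ge Y_0^--O(|B|n^{-1/20}).
\]
With probability $1-o(1)$ this holds for all of the at most $n^3$ choices of $(h,v,v')$. Suppose that it does, and that the process reaches step $h$. As $d_x(0)=O(1)$ and $d_x(h-1)=0$, we get
\[
T(v,v'):=\E_{x\in B}K_x(v)K_x(v')=\big(1\pm O(\gamma_{t-1})\big)\E_{x\in B}C_x(v,v')+o(1).
\]
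By (c) and~\ref{B2}, each $v\in U_h$ therefore satisfies $\E_{v'\in U_h}|T(v,v')-1|=O(\gamma_{t-1})$. By~\eqref{eq:M} we have $(M_h^{\mathsf T}M_h)(v,v')=(1+o(1))T(v,v')/b_h$. So the left side of~\eqref{eq:mix} is $O(\gamma_{t-1})$, which is at most $\gamma_t$ by the choice of $C_1$. Hence the process does not fail at step $h$.
\end{proof}

\subsection{Counting the outcomes}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $P$ be the distribution of the run of the process, whether successful or not. Give each run the mass
\[
Q=\prod_i\Big(\frac{b_i^{b_i}}{b_i!}\prod_{x\in B_i}M_i'(x,\phi(x))\Big),
\]
the product being over the steps carried out. Applying Lemma~\ref{lem:round} at each step gives $\E_P\log(P/Q)\le0$. The total mass of all runs is at most $e^n$, because $b^b/b!\le e^b$ and a stochastic matrix has permanent at most $1$.

Let $f=o(1)$ be the probability of failure, and let $Q_{\mathrm s}$ be the mass of the successful runs. The log-sum inequality, applied separately to the successful and the failed runs, gives
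\[
0\ge(1-f)\log\frac{1-f}{Q_{\mathrm s}}+f\log\frac f{e^n}.
\]
Hence $Q_{\mathrm s}\ge e^{-o(n)}$.

A successful run is a bijection $\phi$ with $\phi(B_i)=U_i$ for all $i$. By~\eqref{eq:M}, and~\eqref{eq:density} with $S=X$, its mass is at most $(1+O(\delta))^n\cG(\phi)/\prod_ib_i!$. So the average weight of the bijections with $\phi(B_i)=U_i$ for all $i$ is at least $(1-O(\delta))^ne^{-o(n)}$. For a uniformly random bijection, the images of the blocks form a representative partition with probability $1-o(1)$. Thus $\cG^*(H)\ge(1-\eps)^n$.
\end{proof}

\section{The upper bound}\label{sec:upper}

Here we use only the levels. A \emph{cell} is the set of vertices of one level in one part. Fix the image of each cell, and write $U_x$ for the image of the cell containing $x$, so that $|U_x|\ge c|V_x|$. Let $N$ be the number of bijections with these images. It suffices to show that their total weight is at most $(1+\eps)^nN$. Put
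\[
a_x=\E_{v\in U_x}w_x(v),\qquad\bar a_x=\max\{1,a_x\}.
\]

\begin{lemma}\label{lem:bregman}
The sum of $\prod_x(w_x/\bar a_x)$ over these $N$ bijections is at most $e^{o(n)}N$.
\end{lemma}

\begin{proof}
Sum over the cells in decreasing order of level. For a cell of size $b\ge c\sqrt n$, the sum is the permanent of a $b\times b$ matrix whose row sums are at most $b$ and whose entries lie in $[0,T]$, where $T=n^{O(\eta)}$. Let $d=\lceil b/T\rceil$. Each row is dominated by $T$ times a convex combination of $0$--$1$ vectors with exactly $d$ ones.

Br\'egman's inequality~\cite{Bregman} says that a $0$--$1$ matrix with row sums $d_1,\dots,d_b$ has permanent at most $\prod_i(d_i!)^{1/d_i}$. By multilinearity and Stirling's formula, our permanent is therefore at most $\big(T(d!)^{1/d}\big)^b\le e^{o(b)}b!$.
\end{proof}

Fix an integer $h$ with $(1+\eps/2)^h\ge2e$.

\begin{lemma}\label{lem:moment}
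If the coordinates $\phi(x)\in U_x$ are independent and uniform, then $\E\prod_xw_x\bar a_x^{\,h}\le2^n$.
\end{lemma}

\begin{proof}
The function $\bar K_x=w_x/\bar a_x+1-a_x/\bar a_x$ is a probability density on $U_x$, and $w_x/\bar a_x\le\bar K_x\le w_x+1$. Choose the images level by level with these densities, using an independent random seed for each vertex, and write $\bar\E$ for the resulting expectation.

The variable $\bar a_x$ depends only on the seeds in $A(x)$, so each seed influences at most $D=O(1)$ of these variables. Finner's inequality~\cite{Finner} states that non-negative functions $f_i$ of independent variables, with each variable used by at most $D$ of them, satisfy $\E\prod_if_i\le\prod_i(\E f_i^D)^{1/D}$. With $\mu=(h+1)D$ it gives
\begin{equation}\label{eq:finner}
\E\prod_xw_x\bar a_x^{\,h}\le\bar\E\prod_x\bar a_x^{\,h+1}\le\prod_x\big(\bar\E\,\bar a_x^{\,\mu}\big)^{1/D}.
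\end{equation}

The coordinates in $A(x)$ have joint density at most $\prod_{y\in A(x)}c^{-1}(w_y+1)$ with respect to the uniform measure on $\prod_{y\in A(x)}V_y$. For the rest of the proof $\E$ refers to this uniform measure. Expanding the product bounds $\bar\E\,\bar a_x^{\,\mu}-1$ by $O(1)$ times a sum of $O(1)$ terms $\E[W(\bar a_x^{\,\mu}-1)]$, in each of which $W$ is the product of the $w_y$ over a subset of $A(x)$.

Since $a_x\le r_x/c$ and $L$ is large, \ref{T1} gives $\E[W\bar a_x^{\,2\mu}]\le2+2c^{-2\mu}$. In particular $\bar\E\,\bar a_x^{\,\mu}$ is always bounded in terms of $\Delta$ and $\eps$.

Now suppose $\{x\}\notin H$, and let $\Theta(v,v')=\E[W(w_x(v)-1)(w_x(v')-1)]$. Then $\E_{v,v'\in V_x}\Theta^2$ is an alternating sum of sixteen counts of patterns on two copies of $A(x)$ and two copies of $x$. It is therefore at most $16\eta$, and
\[
\E[W(a_x-1)^2]=\E_{v,v'\in U_x}\Theta(v,v')\le4\sqrt\eta/c .
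\]
Using $\bar a_x^{\,\mu}-1\le\mu|a_x-1|\bar a_x^{\,\mu}$ and the Cauchy--Schwarz inequality, we obtain $\bar\E\,\bar a_x^{\,\mu}\le3/2$ for small $\eta$. At most $\eta n$ vertices have $\{x\}\in H$, so the right side of~\eqref{eq:finner} is at most $2^n$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
By Lemma~\ref{lem:bregman}, the bijections with $\prod_x\bar a_x\le(1+\eps/2)^n$ have total weight at most $(1+\eps/2)^ne^{o(n)}N$. There are at most $e^nN$ maps with $\phi(x)\in U_x$ for all $x$. So by Lemma~\ref{lem:moment} the remaining bijections have total weight at most $(1+\eps/2)^{-hn}2^ne^nN\le N$. The sum of the two bounds is at most $(1+\eps)^nN$.
\end{proof}

\section{Labellings with prime sums}\label{sec:primes}

Let $\vartheta(m)=\log m$ if $m$ is prime, and $\vartheta(m)=0$ otherwise. We use the following form of the theorem on linear equations in primes. As usual, prime powers make a negligible contribution and have been discarded.

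\begin{theorem}[Green, Tao and Ziegler~\cite{GT,GT2,GTZ}]\label{thm:GTZ}
Let $\xi_1,\dots,\xi_t\colon\mathbb Z^d\to\mathbb Z$ be non-constant affine forms with pairwise linearly independent linear parts. Suppose that $d$, $t$ and the linear coefficients are at most $C$ in absolute value, and that the constant terms are at most $Cn$ in absolute value. Let $B\subseteq[-n,n]^d$ be a box on which all the forms are positive. Then
\[
\sum_{y\in B\cap\mathbb Z^d}\prod_{i=1}^t\vartheta(\xi_i(y))=\operatorname{vol}(B)\prod_p\beta_p+o_C(n^d),
\]
where $\beta_p$ is $(\frac p{p-1})^t$ times the probability that no $\xi_i$ vanishes at a random point of $\mathbb F_p^d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Take $L$ and $\eta$ from Theorem~\ref{thm:main} with input $\Delta$ and $\eps/2$. Let $q$ be large in terms of these, and let $W$ be the product of the primes up to $q$. For $a\in\mathbb Z_W$ let $V_a=\{1\le v\le n:v\equiv a\pmod W\}$.

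Call a map $X\to\mathbb Z_W$ \emph{admissible} if the preimage $X_a$ of each $a$ has size $|V_a|$ and every edge sums to a unit. Then $N_q(H)$ is $\prod_a|V_a|!$ times the number of admissible maps. Fix one, and define a host by
\[
g_e\big((v_x)_{x\in e}\big)=\alpha_q^{-1}\vartheta\Big(\sum_{x\in e}v_x\Big).
\]
This host has $W$ parts, which is harmless because $\eta$ does not depend on the number of parts.

Consider a pattern $F$ with at most $L$ vertices, rooted at $u\to v$. Write each other variable as $Wy_{u'}+a_{u'}$, where $1\le a_{u'}\le W$. The edge $f$ then gives an affine form whose linear part is $W$ times the indicator vector of $f\setminus\{u\}$. Since $F$ is $k$-uniform with $k\ge2$, these indicator vectors are distinct and non-zero, so they are pairwise independent over every field.

For $p\le q$ each form is a non-zero constant modulo $p$, so $\beta_p=(\frac p{p-1})^{e(F)}$. For $p>q$, pairwise independence and inclusion--exclusion give $\beta_p=1+O_L(p^{-2})$. Theorem~\ref{thm:GTZ} now yields
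\[
\cG(F;u\to v)=1+O_L(1/q)+o(1),
\]
uniformly in $F$, $u$ and $v$. This gives~\ref{T2}, and~\ref{T1} follows by averaging over $v$. Condition~\ref{T3} is immediate. Hence $\cG^*(H)=(1\pm\eps/2)^n$.

The bijections of positive weight are exactly the labellings counted by $P_q(H)$ that reduce to our admissible map. In any labelling, all but $O(n/\log n)$ edge sums lie between $n/\log n$ and $kn$. So each of these bijections has weight $e^{o(n)}(\alpha_q^{-1}\log n)^{e(H)}$. Summing over the admissible maps completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planar}]
A prime edge sum is odd, so the colouring is necessary. Conversely, call its class of size $\lceil n/2\rceil$ the \emph{odd side}, and the other the \emph{even side}. Fix $q$ as in Theorem~\ref{thm:primes}. It suffices to find an admissible map $X\to\mathbb Z_W$.

Let $Q$ be the graph on $\mathbb Z_W$ joining $a$ and $b$ when $a+b$ is a unit. It is regular, and is bipartite between the odd and even residues. By the Chinese remainder theorem, any two residues of equal parity have a common neighbour. We seek a homomorphism $H\to Q$ which takes each value $a$ exactly $|V_a|$ times.

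By a theorem of Lipton and Tarjan~\cite{LT}, there is a set $S$ of $O(n^{3/4})$ vertices such that all components of $H-S$ have at most $\sqrt n$ vertices. We may assume that $S$ contains no isolated vertex of $H$. Let $d(x)\le\infty$ be the distance from $x$ to the set of even-side vertices in $S\cup N(S)$. Then $d(x)\le1$ on $S$, and $d(x)$ has the parity of the side of $x$ whenever it is finite.

For each component $D$ of $H-S$, independently choose a uniform edge $a_Db_D$ of $Q$ with $a_D$ odd, and let $c_D$ be a common neighbour of $1$ and $a_D$. Map $x$ to $d(x)$ if $d(x)\le1$. Map $x\in D$ to $c_D$ if $d(x)=2$. If $d(x)\ge3$, map $x\in D$ to $a_D$ or $b_D$ according to its side. This is a homomorphism, and only $O(n^{3/4})$ vertices have $d(x)\le3$.

Before making the random choices, greedily fix an independent set $I$ of vertices with $d(x)\ge4$ that contains linearly many vertices of each side. The components are small, so by Chebyshev's inequality the following hold with high probability. Each residue is taken $n/W+o(n)$ times. For each edge of $Q$ and each side, linearly many vertices of $I$ on that side lie in components which chose that edge.

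Suppose that $a$ and $a'$ have equal parity, and let $b$ be a common neighbour. There are linearly many vertices of $I$ mapped to $a$ all of whose neighbours are mapped to $b$, and any of them may be moved to $a'$. Such moves do not interfere with one another, since $I$ is independent. The total on each side is already correct, so $o(n)$ moves give each residue $a$ exactly $|V_a|$ preimages.
\end{proof}

\section{Concluding remarks}

\subsection{The constants}

Our $L$ is very large and our $\eta$ very small in terms of $\Delta$. In particular, the exponent in the permitted density $n^{-\eta}$ is far from the exponents known for random hosts. It would be interesting to know whether $L$ can be polynomial in $\Delta$. For the lower bound $L$ already depends on $\Delta$ alone, but our proof of the upper bound uses moments whose order grows as $\eps$ tends to zero.

\subsection{Other congruence problems}

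Theorem~\ref{thm:primes} turns each labelling question into a problem about one fixed modulus, and parity is not the only possible obstruction there. Modulo $3$, no edge of a graph can join the residues $1$ and $2$. This rules out every graph which has an edge between any two disjoint sets of $\lfloor n/3\rfloor$ vertices. We leave open the problem of describing the bounded-degree bipartite graphs that pass all the local tests.

\begin{thebibliography}{99}\small
\bibitem{ABHKP} P.~Allen, J.~B\"ottcher, H.~H\`an, Y.~Kohayakawa and Y.~Person, \emph{Blow-up lemmas for sparse graphs}, arXiv:1612.00622.
\bibitem{ADS} P.~Allen, E.~Davies and J.~Skokan, \emph{Regularity inheritance in hypergraphs}, arXiv preprint, 2019.
\bibitem{AO} N.~Anari and S.~Oveis Gharan, \emph{A generalization of permanent inequalities and applications in counting and optimization}, Proc. STOC 2017.
\bibitem{Bregman} L.~M.~Br\'egman, \emph{Some properties of nonnegative matrices and their permanents}, Soviet Math. Dokl. 14 (1973).
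\bibitem{CC} Campos and Cheng, \emph{Containers meets Park--Pham}, arXiv:2612.07914.
\bibitem{CFG} H.-B.~Chen, H.-L.~Fu and J.-Y.~Guo, \emph{From a consequence of Bertrand's postulate to Hamilton cycles}, arXiv preprint, 2018.
\bibitem{CFZ} D.~Conlon, J.~Fox and Y.~Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).
\bibitem{CK} B.~Cuckler and J.~Kahn, \emph{Entropy bounds for perfect matchings and Hamiltonian cycles}, Combinatorica 29 (2009).
\bibitem{Ego} G.~P.~Egorychev, \emph{The solution of van der Waerden's problem for permanents}, Adv. Math. 42 (1981).
\bibitem{EGJ} S.~Ehard, S.~Glock and F.~Joos, \emph{Pseudorandom hypergraph matchings}, Combin. Probab. Comput. 29 (2020).
\bibitem{EJ} S.~Ehard and F.~Joos, \emph{Decompositions of quasirandom hypergraphs into hypergraphs of bounded degree}, arXiv preprint, 2020.
\bibitem{Fal} D.~I.~Falikman, \emph{Proof of the van der Waerden conjecture on the permanent of a doubly stochastic matrix}, Mat. Zametki 29 (1981).
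\bibitem{Filz} A.~Filz, \emph{Problem 1046}, J. Recreational Math. 14 (1982).
\bibitem{Finner} H.~Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992).
\bibitem{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{GT2} B.~Green and T.~Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem{GTZ} B.~Green, T.~Tao and T.~Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{Hng} E.~K.~Hng, PhD thesis, London School of Economics and Political Science.
\bibitem{Keevash} P.~Keevash, \emph{A hypergraph blow-up lemma}, Random Structures Algorithms 39 (2011).
\bibitem{KSS} J.~Koml\'os, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, \emph{Blow-up lemma}, Combinatorica 17 (1997).
\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
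\bibitem{RR} V.~R\"odl and A.~Ruci\'nski, \emph{Perfect matchings in $\eps$-regular graphs and the blow-up lemma}, Combinatorica 19 (1999).
\bibitem{SK} R.~Sinkhorn and P.~Knopp, \emph{Concerning nonnegative matrices and doubly stochastic matrices}, Pacific J. Math. 21 (1967).
\end{thebibliography}

\end{document}
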